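\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\title{A pointwise Grothendieck-Katz theorem for locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\R{{\bf R}}
\newcommand\C{{\bf C}}
\newcommand\Z{{\bf Z}}
\newcommand\Q{{\bf Q}}
\newcommand\F{{\bf F}}
\newcommand\DD{{\bf D}}
\newcommand\p{\mathfrak p}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\uu{\mathfrak u}
\newcommand\kk{\mathfrak k}
\newcommand\q{\mathfrak q}
\newcommand\B{\mathcal B}
\newcommand\GG{\mathcal G}
\newcommand\CC{\mathcal C}

\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Aut{Aut}
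\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Fil{Fil}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\Sh{Sh}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\vol{vol}

\begin{document}
\maketitle

\begin{abstract}
Using Hecke correspondences, we show that on a locally symmetric variety of higher rank the $p$-curvatures of a connection at any one point generate the Lie algebra of its monodromy group. Hence the Grothendieck-Katz conjecture, and the stronger conjectures of Andr\'e-Christol and Lam-Litt on a single solution, hold for every connection on such a variety. Compact varieties and those of exceptional type are included.
\end{abstract}

\section{Introduction}

The $p$-curvature conjecture predicts that the monodromy of a linear differential equation can be read off from its reductions modulo primes. We prove that on a locally symmetric variety of higher rank it can be read off from these reductions at a single, arbitrary point. The main new observation is that Hecke correspondences can make up for the finite radius of convergence which usually prevents the use of transcendence methods on these varieties.

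Let $(V,\nabla)$ be a vector bundle with integrable connection on a smooth connected complex variety $X$, and let $x\in X(\C)$. Spread these objects out over a finitely generated ring $R\subset\C$. Modulo a maximal ideal $\p$ of residue characteristic $p$ we have the $p$-curvature $\psi_\p(\partial)=\nabla_\partial^p-\nabla_{\partial^p}$. Its value at $x$ is a $p$-linear map
$$\psi_{\p,x}:T_xX\otimes R/\p\longrightarrow \End(V_x)\otimes R/\p .$$
We say that a subspace $\kk\subset\End(V_x)$ {\it contains the $p$-curvatures at $x$} if, for $R$ large enough, its reduction contains the image of $\psi_{\p,x}$ for almost all $\p$, that is, for all $\p$ in a dense open subset of $\Spec R$. There is a similar notion at the generic point.

Let $\g\subset\End V$ be the subbundle whose fibre $\g_x$ is the Lie algebra of the differential Galois group at $x$. Katz showed that $\g$ contains the $p$-curvatures (\cite{Ka2}, Prop.~9.3), and proposed the following converse. Grothendieck's conjecture is the case where the $p$-curvatures vanish.

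\begin{conjecture}[Grothendieck-Katz]\label{conj:GK}
The generic fibre of $\g$ is the smallest algebraic Lie subalgebra of $\End V\otimes\C(X)$ containing the $p$-curvatures.
\end{conjecture}

A stronger conjecture concerns one solution at a time. Let $s$ be a formal horizontal section at $x$, expanded using algebraic local coordinates and an algebraic frame of $V$.

\begin{conjecture}[Lam-Litt \cite{LL}]\label{conj:LL}
Suppose that for each $p$ the coefficients of $s$ of degree at most $\omega(p)$ lie in $R\otimes\Z_{(p)}$, where $\omega(p)/p\to\infty$. Then $s$ is algebraic.
\end{conjecture}

The case where all the coefficients lie in $R$ is the Andr\'e-Christol conjecture.

Grothendieck's conjecture was proved by Katz for Picard-Fuchs equations \cite{Ka1}. The work of the Chudnovskys \cite{CC}, Andr\'e \cite{An2} and Bost \cite{Bo} settles it for solvable monodromy. Esnault and Groechenig showed that a rigid connection on a projective variety is unitary if its $p$-curvatures vanish \cite{EG1}, and proved the conjecture for privileged local systems \cite{EG3}. Much less is known about Conjecture~\ref{conj:LL}. Lam and Litt proved it for Picard-Fuchs equations when $s(x)$ is a cycle class, and Ren \cite{Re} treated families of K3 surfaces with $s(x)$ in the Hodge line. Lam and Litt also handled arbitrary initial conditions for families of elliptic curves, using the solvable case of Grothendieck's conjecture.

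By a locally symmetric variety we mean a quotient $M=\Gamma\backslash D$. Here $D$ is the symmetric space, assumed Hermitian, of an adjoint semisimple $\Q$-group $G$, and $\Gamma\subset G(\Q)\cap G(\R)^+$ is a torsion-free arithmetic subgroup. Farb and Kisin \cite{FK} proved Conjecture~\ref{conj:GK} for all connections on $M$ when every $\Q$-simple factor of $G$ has $\R$-rank $\geq2$ and $\Q$-rank $\geq1$. They also observed that, when $M$ parametrizes abelian varieties, one can argue instead with superrigidity and a theorem of Andr\'e. Our result is the following.

\begin{theorem}\label{thm:main}
Suppose that every $\Q$-simple factor of $G$ has $\R$-rank $\geq 2$. Then for every $(V,\nabla)$ on $M$ and every $x\in M(\C)$, the smallest Lie subalgebra of $\End(V_x)$ containing the $p$-curvatures at $x$ is $\g_x$.
\end{theorem}

\begin{corollary}\label{cor:main}
For $M$ as in Theorem \ref{thm:main}, Conjectures \ref{conj:GK} and \ref{conj:LL} hold for every $(V,\nabla)$ on $M$. In Conjecture \ref{conj:LL} it is enough to take $\omega(p)=p$.
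\end{corollary}

The bound $\omega(p)=p$ is optimal, since coefficients of degree less than $p$ are always $p$-integral. The rank hypothesis cannot be dropped from the theorem. Indeed, on the modular curve ${\bf P}^1-\{0,1,\infty\}$ the expansion of $\log(4t(1-t))$ at $t=1/2$ is $p$-integral in all degrees less than $2p$. We prove nothing about the two conjectures for general connections in rank one.

Superrigidity reduces the theorem to the adjoint bundle. At a special point its $p$-curvatures can be computed. At any other point, a failure of the theorem produces a solution with very small denominators, and we must show that this solution is algebraic. The criteria of \cite{An2} and \cite{Bo} do not apply, because $D$ is bounded. For groups such as $E_6$ and $E_7$ there is also no abelian variety to which one could apply them. We therefore run the argument on a whole Hecke orbit of $x$. This costs nothing at any place, while the Hecke correspondence at a suitable prime $p$ gains a fixed multiple of $(\log p)/p$. The sum of these gains diverges.

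In \S2 we deduce Theorem \ref{thm:main} from two statements. The first, proved in \S3, rests on a Frobenius structure of the kind constructed by Esnault and Groechenig. The second, proved in \S4, is the algebraicity theorem just described.

\section{Proof of the main theorem}

\subsection{Automorphic bundles}

A representation of $G_\C$ gives a local system on $M$, and so a connection with regular singularities, called an automorphic bundle. Let $\h$ be the one attached to the adjoint representation. It is a bundle of Lie algebras with a Hodge filtration $\h=\Fil^{-1}\supset\Fil^0\supset\Fil^1$. The subalgebra $\Fil^0$ is parabolic, and the Kodaira-Spencer map $TM\to\h/\Fil^0$ is an isomorphism.

The following are defined over $\overline\Q$ (\cite{De2}, \cite{Mi}): the variety $M$, its special points, the automorphic bundles with their filtrations, the Hecke correspondences with their action on these bundles, and the maps induced by morphisms of Shimura data. We write $E\subset\C$ for a sufficiently large Galois number field. For an unramified prime $\p$ of $E$ we embed $\mathcal O_{E,\p}$ in $W=W(\overline\F_p)$.

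Fix $x\in M(E)$, coordinates $t=(t_1,\dots,t_d)$ centred at $x$, and a trivialization of the filtered Lie algebra $\h$ on an \'etale neighbourhood of $x$. Let $\GG$ be the adjoint group of $\h_x$. Parallel transport from $x$ is an element $Y(t)\in\GG(E[[t]])$. We write $t^p=(t_1^p,\dots,t_d^p)$ and
$$\B=\Big\{\sum a_\nu t^\nu\in W[1/p][[t]] \;:\; v_p(a_\nu)\geq-2\lfloor|\nu|/p^2\rfloor\Big\}.$$
This is a local ring, stable under substitution of integral series without constant term. Its elements are integral in degrees less than $p^2$.

\begin{proposition}\label{prop:frob}
Let $G$ be $\Q$-simple of $\R$-rank $\geq2$. For almost all $\p$, the map $\psi_{\p,x}$ of $\h$ is injective over $\overline\F_p$, and its image $\uu_\p(x)$ is the nilradical of a parabolic subalgebra of $\h_x\otimes\overline\F_p$. If $\uu$ is the nilradical of any parabolic over $W$ lifting this one, then
$$Y(t)=B(t)\exp\big(z(t^p)/p\big),\qquad z(t)=\sum_{\nu\neq0}z_\nu t^\nu/\nu!,$$
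where $B\in\GG(\B)$, each $z_\nu\in\uu$, and the linear coefficients of $z$ form a basis of $\uu$.
\end{proposition}

Now let $x_0$ be a special point, so that its Hodge structure factors through a maximal $\Q$-torus $T\subset G$. Each $\gamma\in T(\Q)$ defines a branch of a Hecke correspondence which fixes $x_0$ and acts on $\h_{x_0}$ by $\Ad\gamma$. Choose $\gamma$ so that the values $\alpha(\gamma)$ of the roots are distinct and different from $1$. Then the root spaces $\h_\alpha\subset\h_{x_0}$ are eigenspaces of $\gamma$, so we may assume that they are defined over $E$. Let $\Psi$ be the set of roots in $\h_{x_0}^{-1,1}\cong T_{x_0}M$. The Harish-Chandra coordinate at $x_0$ is the series $\tau\in\h_{x_0}^{-1,1}\otimes E[[t]]$ defined by $Y(t)^{-1}\Fil=\exp(\tau(t))\Fil$. We consider the following condition on $x_0$.
\begin{itemize}
\item[$(*)$] For almost all $\p$ of degree one, the components of $p\tau$ lie in $\B$, and $p\tau\equiv A(t^p)$ modulo $p$ and terms of degree $\geq p^2$. Here $A$ is a polynomial map over $W$, with $A(0)=0$, whose linear part is injective modulo $p$.
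\end{itemize}

\begin{theorem}\label{thm:alg}
Let $X$ be a locally symmetric variety of positive dimension attached to a $\Q$-simple adjoint group $H$ of any rank. Suppose that $X$ has a special point satisfying $(*)$. Let $V$ be an automorphic bundle, let $x\in X(E)$ have Mumford-Tate group $H$, and let $v\in V_x$. If the components of the horizontal section through $v$ lie in $\B$ for almost all $\p$, then $v$ is fixed by $H$.
\end{theorem}

\subsection{Special points}

\begin{lemma}\label{lem:special}
Let $G$ be $\Q$-simple of $\R$-rank $\geq2$, and let $x_0$ be special. Then no proper Lie subalgebra of $\h_{x_0}$ contains the $p$-curvatures at $x_0$, and $x_0$ satisfies $(*)$.
\end{lemma}

\begin{proof}
Take $\gamma$ as above, and let $\sigma\in{\rm Gal}(E/\Q)$ be the Frobenius at $\p$. For almost all $\p$, functoriality gives $\psi_{\p,x_0}(\gamma\xi)=\Ad\gamma\,\psi_{\p,x_0}(\xi)$. If $\xi$ spans $\h_\alpha$ with $\alpha\in\Psi$, then $\psi_{\p,x_0}(\xi)$ is nonzero by Proposition \ref{prop:frob}, and has eigenvalue $\alpha(\gamma)^p\equiv(\sigma\alpha)(\gamma)$. Hence
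$$\uu_\p(x_0)=\bigoplus_{\alpha\in\Psi}\h_{\sigma\alpha}.$$
By Chebotarev's theorem, a subalgebra containing the $p$-curvatures contains $\h_{\sigma\alpha}$ for all $\sigma$ and all $\alpha\in\Psi$. Complex conjugation acts on the roots by $-1$. The $\h_{\pm\alpha}$ with $\alpha\in\Psi$ generate the simple ideals belonging to the noncompact factors of $G_\R$, and the Galois group permutes the simple factors transitively. This proves the first claim.

If $\sigma=1$ we may take $\uu=\h_{x_0}^{-1,1}$ in Proposition \ref{prop:frob}. As $\B$ is local and $B(0)=1$, we have $B^{-1}\Fil=\exp(\beta)\Fil$ with $\beta\in\uu\otimes\B$. So $p\tau=-z(t^p)+p\beta$, which gives $(*)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

{\it Step 1: reduction to $\h$.} The boundary of the Baily-Borel compactification has codimension $\geq2$. So holomorphic sections of algebraic bundles on $M$ are algebraic \cite{Se}, and every $(V,\nabla)$ is isomorphic to the regular singular connection with the same monodromy. Margulis superrigidity (\cite{Ma}, VIII, Thm.~B) says that any complex representation of $\Gamma$ agrees, on a subgroup of finite index, with an algebraic representation $\rho$ of the simply connected cover of $G_\C$.

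The theorem is insensitive to finite \'etale covers. We may thus assume that $\Gamma$ is a product of neat groups, one in each $\Q$-simple factor, and that there is a horizontal map $d\rho:\h\to\End V$ with image $\g$. The result of Katz quoted in \S1, applied to $\h\oplus V$, shows that $d\rho$ carries the $p$-curvatures of $\h$ to those of $V$. So it suffices to show that no proper subalgebra $\kk\subset\h_x$ contains the $p$-curvatures at $x$. For this we may assume that $G$ is $\Q$-simple.

Suppose that such a $\kk$ exists. Spread out $(x,\kk)$ over a ring $R\supset\mathcal O_E$ so that $\kk$ is a direct summand and the containment holds at all maximal ideals. Specializing by an $\mathcal O_E$-algebra map $R\to\overline\Q$ and enlarging $E$, we may assume that $x$ and $\kk$ are defined over $E$.

\medskip
{\it Step 2: a solution with small denominators.} We claim that some proper parabolic $\q\subset\h_x$ contains the $p$-curvatures at $x$. Choose a simple ideal $\mathfrak s\not\subset\kk$, and a maximal proper subalgebra $\mathfrak l$ of $\mathfrak s$ containing $\kk\cap\mathfrak s$. It contains the $\mathfrak s$-component $\uu'_\p$ of $\uu_\p(x)$ for almost all $\p$. A maximal subalgebra of a simple Lie algebra is parabolic or semisimple (\cite{Bou}, VIII, \S10). In the first case the claim follows.

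In the second case write $\mathfrak s=\mathfrak l\oplus\mathfrak l^\perp$, using the Killing form. The centralizer of $\mathfrak l^\perp$ in $\mathfrak l$ is an ideal of $\mathfrak s$, so it is zero, and it remains zero modulo almost all $\p$. Now $\mathfrak l^\perp\subset(\uu'_\p)^\perp$ normalizes $\uu'_\p$, so $[\mathfrak l^\perp,\uu'_\p]\subset\mathfrak l^\perp\cap\mathfrak l=0$. Thus $\uu'_\p=0$, and the inverse image of any proper parabolic of $\mathfrak s$ will do.

Let $k=\dim\q$ and $V=\wedge^k\h$. Let $v$ span $\wedge^k\q$, and let $s=Yv$. Since $\q$ is not an ideal, $\h_x$ does not kill $v$. Over $\overline\F_p$, the parabolic with nilradical $\uu_\p(x)$ shares a maximal torus with $\q$. Lift this torus to the parabolic subgroup of $\GG_W$ with Lie algebra $\q$. The corresponding sum of root spaces is a lift $\uu\subset\q\otimes W$ of $\uu_\p(x)$. It kills $v$, so $s=Bv$ by Proposition \ref{prop:frob}. Hence the components of $s$ lie in $\B$ for almost all $\p$.

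\medskip
{\it Step 3: algebraicity on a special subvariety.} Let $G'$ be the Mumford-Tate group of $x$, and let $H_i$ be the $\Q$-simple factors of its adjoint group. The smallest special subvariety through $x$ is the image of an unramified map $f:X'=\prod X_i\to M$, with $X_i$ attached to $H_i$ and of sufficiently small level. We have $x=f(x')$, where the $i$-th coordinate of $x'$ has Mumford-Tate group $H_i$. Choose a special point $x_0'\in X'$. Then $x_0=f(x_0')$ is special. (If $x$ is special, $X'$ is a point.)

The map $f$ is linear in Harish-Chandra coordinates, and its differential is injective modulo almost all $\p$. So $(*)$ for $x_0$ implies $(*)$ for each coordinate of $x_0'$.

Restrict $s$ to the copy of $X_i$ through $x'$. There $V$ comes from a representation of the simply connected cover of $H_i$. Decompose $v$ under the centre of this cover. A tensor power of each component lies in an automorphic bundle on $X_i$, and Theorem \ref{thm:alg} shows that it is fixed. As $H_i$ is semisimple, $\Lie H_i$ kills $v$. This holds for every $i$, so $f^*s$ extends to an algebraic horizontal section $s'$ on $X'$.

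\medskip
{\it Step 4: passage to the special point.} Choose an affine open subset of $M$ containing $x$ and $x_0$, with \'etale coordinates and a frame of $V$. Since $s$ is integral in degrees less than $p^2$, the section $f^*(\psi_\p(\partial_j))\,s'$ vanishes modulo $\p$ to order at least $p^2-p$ at $x'$. The matrix $\psi_\p(\partial_j)=\nabla_{\partial_j}^p$ has poles of order $O(p)$. So the components of this section are rational functions on $X'$ whose polar divisors have degree $O(p)$, and they vanish identically for large $p$.

Thus the $p$-curvatures at $x_0$ kill $s'(x_0')$. By Lemma \ref{lem:special}, so does $\h_{x_0}$. As $s'$ is horizontal, $\h_x$ kills $v$. This is a contradiction. \qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
A subalgebra containing the $p$-curvatures at the generic point contains them at every point of a dense open set. This gives Conjecture \ref{conj:GK}. If $s$ is $p$-integral in degrees $\leq p$, apply $\nabla_{\partial_j}^p$ to its truncation and evaluate at $x$. This gives $\psi_{\p,x}(\partial_j)s(x)=0$. By Theorem \ref{thm:main}, $\g_x$ kills $s(x)$. So $s$ extends to an algebraic section on a finite \'etale cover of $M$.
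\end{proof}

\section{Frobenius structures and rigidity}

In this section $G$ is $\Q$-simple of $\R$-rank $\geq2$, and we may assume that $\Gamma$ is neat.

\subsection{The Frobenius structure on the adjoint bundle}

The method of this subsection is that of Esnault and Groechenig (\cite{EG1}, \cite{EG2} and the appendix to \cite{PST}). We give the argument because we need compatibility with the Lie bracket.

Let $\overline M$ be a smooth projective compactification of $M$ with simple normal crossings boundary. Write $\h=\bigoplus\h_j$ as a sum of simple ideals. These have the same rank and are pairwise nonisomorphic irreducible connections. Their local monodromy is unipotent, and we use their canonical extensions to $\overline M$.

Let $V$ be $\h_j$, or $\Hom(\h_j,\h_{j'})$ with $j\neq j'$. By \cite{Mo}, the logarithmic Higgs bundle $(\gr V,\theta)$ is polystable with vanishing rational Chern classes, and its stable summands correspond to the irreducible summands of $V$. In particular it is semistable and has no nonzero section killed by $\theta$. Both properties persist modulo almost all $\p$.

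For a local logarithmic lift $\varphi$ of Frobenius on the $p$-adic completion of $\overline M_W$, put
$$\CC(V)=\varphi^*\Big(\sum_i p^{-i}\Fil^iV\Big).$$
For large $p$ these glue by Taylor's formula to a bundle with logarithmic connection and nilpotent residues, compatibly with tensor operations (\cite{Fa}, II). Modulo $p$ it is the inverse Cartier transform of $(\gr V,\theta)$ (\cite{OV}, \cite{LSZ}). Thus $\CC(V)/p$ has a horizontal filtration with graded pieces $F^*\gr^iV$, where $F$ is the absolute Frobenius. These pieces carry their canonical connections, and the $p$-curvature induces $\pm F^*\theta$ on them.

By Cartier descent, the saturation of the associated graded of a horizontal subsheaf of $\CC(V)/p$ is the pullback under $F$ of a $\theta$-stable subsheaf. Similarly, the leading term of a horizontal section is the pullback of a section killed by $\theta$. Hence, for almost all $\p$:
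\begin{itemize}
\item[(a)] horizontal subsheaves of $\CC(V)/p$ have degree $\leq0$;
\item[(b)] $\CC(V)/p$ has no nonzero horizontal section.
\end{itemize}
The same is true on any fixed finite \'etale cover of $\overline M$.

\begin{lemma}\label{lem:frob}
For almost all $\p$ there is a horizontal isomorphism of bundles of Lie algebras $\CC(\h)\cong\h$ over $W$.
\end{lemma}

\begin{proof}
By superrigidity every representation of $\Gamma$ is semisimple, so $H^1(\Gamma,-)$ vanishes on all of them. It follows that there are finitely many representations of each dimension. Let $V_1,\dots,V_e$ be the logarithmic connections on $\overline M$ with nilpotent residues and the same rank as the $\h_j$. They are canonical extensions, and being finite in number they may be defined over $E$. The logarithmic de Rham group $H^1(\End V_l)$ vanishes \cite{De1}, and so it vanishes modulo almost all $\p$.

The bundles $\CC(\h_j)/p$ have the Hilbert polynomial of a trivial bundle. By (a), no proper step of their Harder-Narasimhan filtrations is horizontal. The second fundamental forms are therefore nonzero, and this bounds the gaps between successive slopes independently of $\p$. Bundles with fixed Hilbert polynomial and bounded maximal slope form a bounded family, even in mixed characteristic (\cite{La}, \S4). So all the $\CC(\h_j)/p$ occur in one family of logarithmic connections with nilpotent residues, over a base of finite type over $\mathcal O_E$. The locus where the fibre is geometrically isomorphic to some $V_l$ is constructible, and it contains all points of characteristic zero. Hence for almost all $\p$ we have $\CC(\h_j)/p\cong V_l/p$ for some $l$. The obstructions to lifting this isomorphism lie in $H^1(\End V_l/p)=0$. Thus $\CC(\h_j)\cong V_l$ over $W$.

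By Grothendieck's existence theorem, $V_l$ acquires an algebraic horizontal bracket. After embedding $W$ in $\C$ over $\mathcal O_E$, its monodromy is a map $\Gamma\to\Aut(\mathfrak s)$, with $\mathfrak s$ simple of the same dimension as the simple factors of $\Lie G_\C$. The image is infinite, by (b) applied on an \'etale cover of $\overline M$ trivializing those of $V_1,\dots,V_e$ which have finite monodromy. By superrigidity, on a normal subgroup of finite index the monodromy is the adjoint action on one simple factor. The same then holds on $\Gamma$, since the inner automorphisms have trivial centralizer in $\Aut(\mathfrak s)$.

So $\CC(\h_j)\cong\h_{j''}$ for some $j''$. By Schur's lemma the isomorphism respects the brackets up to a scalar. This scalar is a unit, as both brackets are nonzero modulo $p$, so we can scale it away. Finally $j\mapsto j''$ is injective, by (b) for $\Hom(\h_j,\h_{j'})$.
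\end{proof}

\subsection{Proof of Proposition \ref{prop:frob}}

Take $\varphi(t)=t^p$, and let $\sigma$ be the Frobenius of $W$. Let $\mu$ be a cocharacter of $\GG_W$ splitting the Hodge filtration, with weight $-i$ on $\gr^i$. Then $\sum p^{-i}\Fil^i\h=\mu(p)\h$. Lemma \ref{lem:frob} gives an isomorphism $\Phi(t)$ from $\h_x^\sigma$ to $\h_x$ over $W[[t]]$ such that
$$Y(t)=\Phi(t)\,\mu^\sigma(p)^{-1}\,Y^\sigma(t^p)\,\mu^\sigma(p)\,\Phi(0)^{-1}.$$
Let $\mathcal R$ be the local ring of series $\sum a_\nu t^\nu/\nu!$ with $a_\nu\in W$. Transporting $\mu^\sigma$ and $Y^\sigma$ by $\Phi(0)$, we get a cocharacter $\lambda$ and an identity
\begin{equation}\label{eq:Y}
Y(t)=B_1(t)\,\lambda(p)^{-1}Y_1(t^p)\lambda(p),
\end{equation}
with $B_1\in\GG(W[[t]])$, $Y_1\in\GG(\mathcal R)$ and $Y_1(0)=1$.

Let $\uu$ be the weight $1$ space of $\lambda$. It is the nilradical of a parabolic, and is abelian. In the big cell write $Y_1=b\exp(z)$, where $z\in\uu\otimes\mathcal R$ and $b$ lies in the parabolic of weights $\leq0$. Then $\lambda(p)^{-1}b\lambda(p)\in\GG(\mathcal R)$, and $\lambda(p)^{-1}\exp(z)\lambda(p)=\exp(z/p)$. Since $v_p(n!)\leq2\lfloor n/p\rfloor$, the substitution $t\mapsto t^p$ carries $\mathcal R$ into $\B$. So $Y=B\exp(z(t^p)/p)$ with $B\in\GG(\B)$.

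The frame $B$ is integral in degrees less than $p^2$, so it may be used to compute $\psi_{\p,x}$. In this frame $\nabla_{\partial_i}=\partial_i-t_i^{p-1}(\partial_iz)(t^p)$, and therefore
\begin{equation}\label{eq:psi}
\psi_{\p,x}(\partial_i)\equiv(\partial_iz)(0)\pmod p.
\end{equation}
The $(\partial_iz)(0)$ form a basis of $\uu$, because the Kodaira-Spencer map is an isomorphism. This proves the proposition for one lift $\uu$.

Any other lift is the weight $1$ space of $\lambda'=h\lambda h^{-1}$, for some $h\in\GG(W)$ with $h\equiv1$ modulo $p$. The weights of $\lambda$ on $\h_x$ are $\geq-1$, so $\lambda(p)h\lambda(p)^{-1}\in\GG(W)$. Hence $\lambda'(p)=h'\lambda(p)$ with $h'\in\GG(W)$. So (\ref{eq:Y}) holds for $\lambda'$, with $Y_1$ replaced by $h'Y_1h'^{-1}$, and we argue as before. The linear coefficients again form a basis, by (\ref{eq:psi}). \qed

\section{Hecke correspondences and algebraicity}

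We prove Theorem \ref{thm:alg} by estimating an interpolation determinant, in the manner of M.~Laurent, at every place.

\subsection{Interpolation on leaves}

\begin{lemma}\label{lem:interp}
Let $\mathcal Y\subset{\bf A}^l$ be a smooth affine complex variety with a nonsingular algebraic foliation of rank $d$. Let $y_1,\dots,y_n$ be distinct points, none lying on an algebraic curve tangent to the foliation. Let $\mathcal A$ be the product of the completed local rings of the leaves at the $y_i$, and $\mathfrak m$ its radical. Then there is a function $m(N)=o(N)$ such that the polynomials of degree $\leq m(N)$ map onto $\mathcal A/\mathfrak m^{N+1}$.
\end{lemma}

\begin{proof}
Fix an integer $\kappa\geq1$. Say that a polynomial has weight $e\geq1$ if its degree is at most $e$ and its image lies in $\mathfrak m^{\kappa e}$. We claim that each $y_i$ is isolated in the common zero locus on $\mathcal Y$ of all polynomials which have a weight.

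Otherwise this locus contains an irreducible curve $C$ through $y_i$. Choose a smooth point $y\in C$ at which $C$ is not tangent to the foliation. Near $y$, the leaves through $C$ sweep out a smooth germ $Z$ of dimension $d+1$. Choose $d$ regular vector fields along the foliation which span it at $y$. They raise degrees by at most some integer $c\geq0$. Let $f$ have degree $\leq e$ and image in $\mathfrak m^{(\kappa(c+1)+1)e}$. Its derivatives of order $\leq e$ along these fields have weight $(c+1)e$, so they vanish on $C$. Hence the $e$-jet of $f|_Z$ at $y$ vanishes. On polynomials of degree $\leq e$, the hypothesis on $f$ imposes $O(e^d)$ linear conditions, while the conclusion imposes $\binom{e+d+1}{d+1}$ independent ones. This is absurd for large $e$.

So there are $f_1,\dots,f_k$, of weights $e_1,\dots,e_k$, generating an ideal of finite codimension in $\mathcal A$. Choose finitely many polynomials $h_j$ spanning the quotient. The products $h_jf_1^{\beta_1}\cdots f_k^{\beta_k}$ span $\mathcal A/\mathfrak m^{N+1}$, and those with $\kappa\sum\beta_ie_i>N$ map to zero. Thus degree $N/\kappa+O(1)$ suffices. Since $\kappa$ was arbitrary, the lemma follows.
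\end{proof}

\subsection{A disc around the special point}

Theorem \ref{thm:alg} is insensitive to finite \'etale covers. So we may take $X$ to be the identity component of a Shimura variety $\Sh_J$ for $H$, with $J=\prod J_\ell$ neat. Put $d=\dim X$. Let $x_0$ be the special point, $T$ its torus, and $\mu$ the cocharacter of $T$ with weight $1$ on $\Psi$, weight $-1$ on $-\Psi$, and weight $0$ on the other roots. From now on $E$ is fixed, and splits $T$.

Let $\mathcal P$ be the set of primes $\p=(\pi)$ of $E$ of degree one, with $\pi\equiv1$ modulo a fixed, sufficiently divisible integer. We keep only one such $\p$ above each $p$, and we discard finitely many when convenient. By Chebotarev's theorem,
\begin{equation}\label{eq:diverge}
\sum_{\p\in\mathcal P}\frac{\log p}{p}=\infty .
\end{equation}

Fix $\p\in\mathcal P$ and any embedding $\overline\Q\subset\C_p$ above it. Then $J_p=H(\Z_p)$, and $T$ is split over $\Z_p$. The element $\gamma=N_{E/\Q}(\mu(\pi))\in T(\Q)$ lies in $J_\ell$ for all $\ell\neq p$, and its component $\gamma_p$ lies in $\mu(p)T(\Z_p)$. Let $U$ be the abelian unipotent group with roots $\Psi$. Put $U_0=U(\Z_p)$ and $U_1=\gamma_p^{-1}U_0\gamma_p=U(p^{-1}\Z_p)$. Let $\DD(\rho)$ be the closed polydisc of radius $\rho$ about $x_0$, and put
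$$r=p^{-4/p^2},\qquad\DD=\DD(r).$$
The next lemma is a substitute for Serre-Tate theory. For modular curves, $U_1/U_0$ would act by multiplying the Serre-Tate coordinate by $p$-th roots of unity. By a component in a tower of covers we mean a compatible system of connected components.

\begin{lemma}\label{lem:disc}
The inverse image of $\DD$ in the tower $\Sh_{J^p}$ has a component $\tilde\DD$ which is stable under $U_1$ and whose stabilizer in $J_p$ is $U_0$. The horizontal sections of $V$ converge on $\DD$ and are $U_1$-invariant. For $u\in U_1-U_0$ and $z\in\DD$,
\begin{equation}\label{eq:move}
rp^{-1/(p-1)}\leq|uz-z|\leq p^{-1/p}.
\end{equation}
\end{lemma}

\begin{proof}
By $(*)$, the terms of $p\tau$ of degree $\geq p^2$ are bounded by $p^{-2}$ on $\DD$. So $p\tau=A(t^p)+ph$, where $h$ is an integral polynomial plus a series bounded by $1/p$. There are two consequences. First, the linear part of $A$ gives the dominant term, so $p\tau$ is a finite map of degree $p^d$ from $\DD$ onto the polydisc of radius $r^p$. Second, $|d\tau-d\tau(0)|<1$ on $\DD$. Integrating, we see that $\tau$ maps every polydisc in $\DD$ of radius less than $rp^{-1/(p-1)}$ isomorphically onto one of the same radius. This applies to $\DD(r^p)$.

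Now $\gamma$ acts on $T_{x_0}X$ as $p$ times an integral automorphism. Therefore
$$\phi=\tau^{-1}\circ\gamma\circ\tau:\DD\longrightarrow\DD(r^p)$$
is defined, and is finite of degree $p^d$. For $\rho\leq r^p$ it maps $\DD(\rho)$ onto $\DD(\rho/p)$.

Let $a,b$ be the two projections of the Hecke correspondence given by right translation by $\gamma_p^{-1}$. The germ of $\phi$ at $x_0$ is a branch of $b\circ a^{-1}$, because $[z,\gamma_p^{-1}]=[\gamma z,1]$ in $\Sh_{J^p}(\C)$ and $\gamma$ is linear in the coordinate $\tau$. So $b=\phi\circ a$ on a connected component $Z$ of $a^{-1}\DD$. The map $b$ is injective on the fibre of $a$ over a Hodge generic point, since such a point has trivial stabilizer in $H(\Q)$. So it is injective on a general fibre, and $a:Z\to\DD$ is an isomorphism. As $b:Z\to\DD(r^p)$ is finite and \'etale, $Z$ is also a component of $b^{-1}\DD(r^p)$.

The point $[x_0,1]$ of the tower is fixed by $\gamma_p$. Let $\tilde\DD(\rho)$ be the component over $\DD(\rho)$ through this point, and let $\Pi(\rho)\subset J_p$ be its stabilizer. What we have proved about $Z$ says that $\tilde\DD(r)\gamma_p^{-1}=\tilde\DD(r^p)$, that $\gamma_p\Pi(r)\gamma_p^{-1}\subset\Pi(r^p)$, and that
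$$[\,\Pi(r^p):\Pi(r^p)\cap\gamma_pJ_p\gamma_p^{-1}\,]=p^d.$$
Likewise $\gamma_p\Pi(\rho)\gamma_p^{-1}\subset\Pi(\rho/p)$ for $\rho\leq r^p$. A finite \'etale cover splits near a $\C_p$-point, so $\Pi(\rho)\to1$ as $\rho\to0$. Hence conjugation by $\gamma_p$ contracts $\Pi(r)$ to the identity, and so $\Pi(r^p)\subset\Pi(r)\subset U_0$. By the index formula, the closed subgroup $\Pi(r^p)$ maps onto $U(\F_p)$. Thus $\Pi(r^p)=\Pi(r)=U_0$.

It follows that $U_1$ preserves $\tilde\DD=\tilde\DD(r^p)\gamma_p$ and acts freely on its points. Horizontal sections converge on $\DD(r^p)$, as $r^p<p^{-1/(p-1)}$. Translating by $\gamma_p$ gives a basis of $U_1$-invariant horizontal sections on $\tilde\DD$, and these descend to $\DD$.

Finally $uz\neq z$ and $\phi(uz)=\phi(z)$, so $\tau(uz)=\tau(z)$. The lower bound in (\ref{eq:move}) follows from the injectivity of $\tau$ on small polydiscs. Also $|A((uz)^p)-A(z^p)|\leq1/p$, and $A$ is an isometry of the open unit polydisc. Hence $|uz-z|^p\leq1/p$.
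\end{proof}

\subsection{The gain at a Hecke prime}

Let $S\subset\mathcal P$ be finite. Let $g$ be the finite adelic point of $H$ with component $\mu(p)$ for $\p\in S$, and $1$ elsewhere. From now on $a,b:\Sh_{J\cap gJg^{-1}}\to\Sh_J$ denote the projection and the translation by $g$, and $n=\deg a$.

Fix, independently of $S$, an affine open set $X^\circ\subset X$ containing $x$ and $x_0$, with \'etale coordinates $t$ and a frame of $V$. Let $\omega$ be the canonical bundle. Given $P\in H^0(\Sh_J,\Sym(V^*)\otimes\omega^e)$ and a horizontal section $s$ of $V$ on a polydisc in $X^\circ$, the isomorphism $a^*V\cong b^*V$ gives a function
\begin{equation}\label{eq:f}
f=(b^*P)(a^*s)\,/\,a^*(dt_1\wedge\dots\wedge dt_d)^e
\end{equation}
on the inverse image of the polydisc under $a$. We expand it in the coordinates $t\circ a$.

We use the following non-archimedean Schwarz lemma. {\it Let a smooth affinoid be finite and flat over a closed polydisc, and \'etale over its centre. If $f$ vanishes to order $\geq k$ at every point above the centre, then at each of these points its part of degree $k$ is bounded on the polydisc by $\sup|f|$.} To see this, restrict over a line $\zeta\mapsto\zeta\xi$, $|\zeta|\leq1$. Then $f/\zeta^k$ is analytic, and it attains its maximum above $|\zeta|=1$.

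By a box in $\C_p^d$ we mean the image of the unit polydisc under an invertible linear map. Its volume is the absolute value of the determinant.

\begin{lemma}\label{lem:gain}
Let $\p\in S$ and $z\in\DD$. There are boxes $\Omega_{z'}$, for $z'\in a^{-1}(z)$, with
$$\prod_{z'}\vol(\Omega_{z'})\geq r^{dn}p^{n/(4p)},$$
and with the following property. If a function $f$ of the form (\ref{eq:f}) on $a^{-1}\DD$ vanishes to order $\geq k$ on $a^{-1}(z)$, then its part of degree $k$ at $z'$ is bounded on $\Omega_{z'}$ by $\sup|f|$.
\end{lemma}

\begin{proof}
By the Schwarz lemma, the polydisc of radius $r$ serves at every $z'$. We will find a box of volume at least $p^{1/2}r^d$ at $n/(2p)$ or more of the points.

Let $\hat\DD$ be the inverse image of $\tilde\DD$ in the full tower of Shimura varieties, and lift $z$ to $\hat\DD$. The points $z'$ then correspond to the cosets $g'J\subset JgJ$. Call $z'$ {\it good} if $g'Jg'^{-1}$ contains an element $u\in U_1-U_0$. This depends only on the coset $g'_pJ_p$.

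Since $\mu$ is minuscule, $J_p\mu(p)J_p/J_p$ is the set of $\F_p$-points of a flag variety of dimension $d$. So it has at most $2p^d$ elements. Choose positive roots containing $\Psi$ for which $\mu$ is dominant, and a simple root $\alpha\in\Psi$. Put $\mu'=s_\alpha\mu$. The coset $\mu'(p)J_p$ is good, as $\langle\alpha,\mu'\rangle=-1$. So is its orbit under the $\Z_p$-points of the Borel subgroup, since these normalize $U_0$ and $U_1$. Exactly $d-1$ positive roots $\beta$ satisfy $\langle\beta,\mu'\rangle=1$, so the orbit has $p^{d-1}$ elements. Thus at least $n/(2p)$ points are good.

Let $z'$ be good. The quotient $Z$ of $\hat\DD$ by $(J^p\times U_0)\cap g'Jg'^{-1}$ is a union of components of $a^{-1}\DD$, and it contains $z'$. The element $u$ commutes with $J^p\times U_0$, so it acts on $Z$. It preserves $b$ and, by Lemma \ref{lem:disc}, $s$. Hence it preserves $f$ up to a unit. So $f$ vanishes to order $\geq k$ at all points of $Z$ above $z,uz,\dots,u^{p-1}z$.

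We pass a curve through these points, as in Poonen's interpolation of iterates \cite{Po}. By (\ref{eq:move}), the operator $u^*-1$ on $\mathcal O(\DD)$ has norm at most $\delta=p^{-1/p}/r<1$. With $t$ centred at $x_0$, put
$$c(\zeta)=\sum_{j=0}^{p-1}\binom{\zeta}{j}\big((u^*-1)^jt\big)(z).$$
This maps the disc $|\zeta|\leq1/\delta$ into $\DD$, and $c(j)=u^jz$ for $0\leq j<p$. In $c'(0)$, the term $j=1$ is $uz-z$, and the others are bounded by $r\delta^2<rp^{-1/(p-1)}$. So some component of $c'(0)$, say the first, has absolute value at least $rp^{-1/(p-1)}$.

Pull $Z$ back by $(\zeta,\eta)\mapsto c(\zeta)+(0,\eta)$, where $|\zeta|\leq1/\delta$ and $\eta\in\C_p^{d-1}$ satisfies $|\eta|\leq r$. Then compose with the finite map
$$(\zeta,\eta)\longmapsto\big(\zeta(\zeta-1)\cdots(\zeta-p+1),\,\eta\big)$$
onto the polydisc of radii $(\delta^{-p},r,\dots,r)$. The Schwarz lemma applies to this composite. As $(p-1)!$ is a unit, it bounds the part of degree $k$ of $f$ at $z'$ on the box spanned by a multiple of $c'(0)$ of length $\delta^{-p}|c'(0)|$ and by vectors of length $r$ along the last $d-1$ axes. The volume of this box is at least $p^{1-4/p-1/(p-1)}r^d\geq p^{1/2}r^d$.
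\end{proof}

\subsection{Proof of Theorem \ref{thm:alg}}

Suppose that $v$ is not fixed by $H$. We fix $S$ and let $N\to\infty$. The constants $c_i$ below are independent of $S$ and $N$. The terms $O(\cdot)$ and $o(\cdot)$ may depend on $S$.

\medskip
{\it The determinant.} The correspondence carries $(x,v)$ to $n$ points $y_i$ in the total space of $V$. They are distinct, since $x$ is Hodge generic. No $y_i$ lies on a horizontal algebraic curve. Indeed, the normalization of such a curve would map nonconstantly to $\Sh_J$ through a Hodge generic point. Its monodromy is infinite, as the symmetric domain is bounded. The connected algebraic monodromy group is normal in the generic Mumford-Tate group \cite{An1}, so it equals $H$. But then $H$ would fix $v$.

Since $\omega$ is ample, there are sections $P_0,\dots,P_l$ of $(\mathcal O\oplus V^*)\otimes\omega^e$, for some $e$, with the following properties. The section $P_0$ lies in $\omega^e$. The set where it is nonzero is affine and contains $b(a^{-1}x)$. Over this set, the $P_i/P_0$ embed the total space of $V$ in ${\bf A}^l$. Put
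$$L=n\binom{N+d}{d},\qquad\Sigma=\sum_{|\nu|\leq N}|\nu|\asymp N^{d+1}.$$
For $z\in X^\circ$, let $s_z$ be the horizontal section whose value at $z$ has the same components as $v$. Choose $L$ monomials of degree $m$ in the $P_i$, and let $f_1,\dots,f_L$ be the functions (\ref{eq:f}) formed with $s_z$. Put
$$\Delta(z)=\det\Big(\frac{\partial^\nu f_j}{\nu!}(z')\Big),$$
with rows indexed by $z'\in a^{-1}(z)$ and $|\nu|\leq N$. Then $\Delta^2$ is a regular function on $X^\circ$, defined over a number field $E'\supset E$ independent of $N$. By Lemma \ref{lem:interp} we can choose $m=o(N)$ and the monomials so that $\Delta(x)\neq0$. Note that $mL=o(\Sigma)$.

At a finite place, suppose that the $f_j$ are bounded by $\Lambda$, and that boxes $\Omega_{z'}$ have the property in Lemma \ref{lem:gain}. Then
\begin{equation}\label{eq:det}
|\Delta(z)|\leq\Lambda^L\prod_{z'}\vol(\Omega_{z'})^{-\Sigma/d}.
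\end{equation}
Indeed, order the rows by $|\nu|$, and make the matrix triangular by integral column operations. The $k$-th diagonal block then consists of the parts of degree $k$ of functions vanishing to order $\geq k$ on $a^{-1}(z)$. In linear coordinates for which each $\Omega_{z'}$ is the unit polydisc, its entries are bounded by $\Lambda$. These changes of coordinates account for the product in (\ref{eq:det}).

\medskip
{\it Places not above $S$.} Normalize absolute values to extend the usual ones on $\Q$, and give a place $w$ of $E$ the weight $d_w=[E_w:\Q_w]/[E:\Q]$. For each $w$ choose $R_w\leq1$ such that $s_x$ converges on a closed polydisc of radius $R_w$ about $x$ in $X^\circ$. By hypothesis, for almost all $w$ we may take $R_w=p^{-4/p^2}$, and then $|s_x|\leq1$ on this polydisc. So $c_1=\sum d_w\log(1/R_w)$ is finite.

At each place $w'$ of $E'$ above $w$, the $f_j$ are bounded over this polydisc by $C_{w'}^m$, with $C_{w'}$ independent of $N$. By spreading out, $C_{w'}=1$ for almost all $w'$. We use the Schwarz lemma and (\ref{eq:det}) at finite places, and Cauchy's inequality at infinite ones. Together, the places not above $S$ contribute at most $c_1n\Sigma+o(\Sigma)$ to the weighted sum of the $\log|\Delta(x)|_{w'}$.

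\medskip
{\it Places above $S$.} Fix a place above $\p\in S$. By Lemma \ref{lem:disc}, the sections $s_z$ with $z\in\DD$ are uniformly bounded on $\DD$. So Lemma \ref{lem:gain} and (\ref{eq:det}) give
\begin{equation}\label{eq:sup}
\log\sup_\DD|\Delta|\leq n\Sigma\Big(\frac{4\log p}{p^2}-\frac{\log p}{4dp}\Big)+o(\Sigma).
\end{equation}

We transfer this estimate from $\DD$ to $x$ by bounding the degree of $\Delta$. Fix a smooth projective compactification of $X^\circ$. Each $\nabla_{\partial_i}$ increases the order of a pole along a boundary divisor by at most a constant. The same constant works for every extension of the valuation to a finite cover, because in characteristic zero logarithmic vector fields lift to logarithmic vector fields. So the entries in row $(z',\nu)$ have poles of order at most $c_2|\nu|+O(m)$. Hence for large $N$ the poles of $\Delta^2$ have order at most $c_3n\Sigma$.

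Scale $\Delta^2$ so that it is integral with nonzero reduction. Its value at $x$ is then at most $1$ in absolute value. The divisor of zeros of its reduction has degree at most $c_4n\Sigma$. So some Taylor coefficient at $x_0$ of degree at most $c_4n\Sigma$ is a unit. Therefore
$$|\Delta(x)|^2\leq r^{-c_4n\Sigma}\sup_\DD|\Delta|^2.$$
Together with (\ref{eq:sup}), this gives
$$\log|\Delta(x)|\leq n\Sigma\Big(\frac{c_5\log p}{p^2}-\frac{\log p}{4dp}\Big)+o(\Sigma).$$

\medskip
{\it Conclusion.} The places above a given $\p\in S$ have total weight $1/[E:\Q]$. Apply the product formula to $\Delta(x)^2$, divide by $2n\Sigma$, and let $N\to\infty$. We obtain
$$\frac{1}{4d\,[E:\Q]}\sum_{\p\in S}\frac{\log p}{p}\;\leq\;c_1+c_5\sum_p\frac{\log p}{p^2}.$$
The right side is finite and independent of $S$. This contradicts (\ref{eq:diverge}). \qed

\end{document}
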